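# The Alperin–McKay–Navarro Conjecture for the Prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Alperin–McKay–Navarro conjecture for $p=2$: there is a bijection preserving 2-adic fields of values between the height zero characters of any 2-block of a finite group and those of its Brauer correspondent. We do so by verifying the inductive condition for all finite simple groups.

## 1. Introduction

The Alperin–McKay conjecture asserts that a $p$-block and its Brauer correspondent have equally many characters of height zero. Navarro [N, Conjecture B] predicted that the arithmetic of these characters is also local. Let $\mathcal H$ be the group of automorphisms of $\mathbb Q^{\rm ab}$ that act on the $p'$-roots of unity as an integral power of $\zeta\mapsto\zeta^p$. The Alperin–McKay–Navarro conjecture says that $\mathcal H$ permutes the two sets of characters in the same way.

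Navarro, Ruhstorfer, Tiep and Vallejo [NRTV] determined which fields occur as fields of values of 2-height zero characters, and so confirmed one consequence of this conjecture. Which fields occur in a given block, and how often? Our main result is the conjecture itself for $p=2$. Below, $\mathbb Q_2$ is the field of 2-adic numbers.

**THEOREM A.** *Let $B$ be a 2-block of a finite group $G$ with defect group $D$, and let $b$ be its Brauer correspondent in $\mathbf N_G(D)$. There is a bijection $\chi\mapsto\chi^*$ from $\mathrm{Irr}_0(B)$ onto $\mathrm{Irr}_0(b)$ that commutes with the stabilizer of $B$ in $\mathrm{Aut}(G)_D\times\mathcal H$. In particular, $\mathbb Q_2(\chi)=\mathbb Q_2(\chi^*)$.*

The closest earlier results are Ruhstorfer's proof of the Alperin–McKay conjecture for $p=2$ [R2], which has no Galois action, and the proof of the McKay–Navarro conjecture for $p=2$ by Ruhstorfer and Schaeffer Fry [RS], which has no blocks. We use both, and with them the Classification of Finite Simple Groups. The blockwise Galois conjecture was known for special classes, such as cyclic or Klein four defect groups [N, Hu] and $p$-solvable groups [Tu]; see also [BN] for alternating groups.

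In a recent preprint, Chen [Ch] reduced the conjecture to an inductive condition (iAMN) on simple groups. Theorem A follows from this reduction, which we state as Theorem 4.1, and the next result.

**THEOREM B.** *Every non-abelian finite simple group satisfies the iAMN condition for $p=2$.*

As a consequence we obtain a block-by-block form of the main theorem of [NRTV]. Its last assertion was known for principal blocks [NT, Ma].

**COROLLARY C.** *Let $B$ be a 2-block of $G$ with defect group $D$, and let $n=|G|_{2'}$. The fields $\mathbb Q(\zeta_n,\chi)$ with $\chi\in\mathrm{Irr}_0(B)$ are exactly the fields $\mathbb Q(\zeta_{2^an})$ with $2^a\le\exp(D/D')$. In particular, the character table of $G$ determines $\exp(D/D')$.*

The inductive condition asks for an equivariant bijection that preserves certain cohomological data. Two general results remove most of the cohomology.

First, the 2-part of the data can always be matched once the odd part is (Theorem 2.4). The proof combines the classical determinant argument for extending characters with the Broué–Puig construction [BrP], as applied to height zero characters by Robinson [Ro].

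Second, the odd part is preserved, both globally and locally, by the equivalences of Bonnafé, Dat and Rouquier [BDR] (Theorem 3.2). Here we use Dade's slashing of endo-permutation modules, which becomes functorial over $\mathbb F_2$ because $\mathbb F_2^\times=1$. Without Galois action, these equivalences were applied to the inductive condition in [R1] by a different method. Our treatment of the remaining isolated blocks follows the outline of [R2].

## 2. Character Triples and Fields

From now on $p=2$. Let $\mu=\mu_{\rm e}\times\mu_{\rm o}$ be the group of all roots of unity, split into its 2-part and its odd part. Let $\mathbb K=\mathbb Q_2(\mu)$, with valuation ring $\mathcal O$ and residue field $k$, and identify $\mu_{\rm o}$ with $k^\times$. The group $\mathcal H$ acts on $\mathbb K$. It is generated by the subgroup $\mathcal I$ fixing $\mu_{\rm o}$ and the element $\varphi$ that squares $\mu_{\rm o}$ and fixes $\mu_{\rm e}$.

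Let $G\trianglelefteq A$ be finite groups, so that $A\times\mathcal H$ acts semilinearly on $\mathbb KA$. Let $B$ be a block of $G$ with maximal Brauer pair $(D,e)$ and Brauer correspondent $b$. We always write
$$N=\mathbf N_G(D),\quad H=\mathbf N_A(D),\quad X=\mathrm{Irr}_0(B),\quad Y=\mathrm{Irr}_0(b),\quad \mathcal T=(H\times\mathcal H)_B .$$

We describe relations between character triples by graded algebras, in the spirit of [MM]. Let $N\le U\le\mathcal T$ and $J=G(U\cap A)$. An element of $\mathbb KJ$ is *homogeneous* if it is supported on one coset of $G$.

For $\chi\in X^U$, the homogeneous units of finite order in $(\mathbb KJe_\chi)^G$ form a central extension $\mathsf E(\chi)$ of $J/G$ by $\mu$, on which $U$ acts. Put $\bar{\mathsf E}(\chi)=\mathsf E(\chi)/\mu_{\rm e}$. If $z\in(\mathcal OJ)^G$ is homogeneous, then $ze_\chi=\omega\epsilon$ with $\omega\in\mathcal O$ and $\epsilon\in\mathsf E(\chi)$. Reducing $\omega$ to $k$ gives an element $z[\chi]\in\bar{\mathsf E}(\chi)\cup\{0\}$.

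For $\psi\in Y^U$ we make the same definitions with $N\trianglelefteq J\cap H$, after deleting from $z$ the terms outside $H$. Then $z[\psi]$ depends only on $\mathrm{Br}_D(z)$.

**Definition 2.1.** Let $\xi,\eta\in X^U\sqcup Y^U$.

(i) We write $\xi\approx_U\eta$ if some $U$-equivariant isomorphism of extensions $\bar{\mathsf E}(\xi)\to\bar{\mathsf E}(\eta)$ sends $z[\xi]$ to $z[\eta]$ for all homogeneous $z\in(\mathcal OJ)^G$.

(ii) We write $\xi\sim_U\eta$ if such a map is induced by a $U$-equivariant isomorphism of extensions $\mathsf E(\xi)\to\mathsf E(\eta)$ that sends $ce_\xi$ to $ce_\eta$ for all $c\in\mathbf C_J(G)$.

We call $B$ *good* for $A$ if there is a $\mathcal T$-equivariant bijection $\Omega:X\to Y$ with $\chi\sim_{\mathcal T_\chi}\Omega(\chi)$ for all $\chi$. We call $B$ *weakly good* if this holds with $\approx$ in place of $\sim$.

A section $xG\mapsto\epsilon_x$ of $\mathsf E(\chi)$ gives a projective representation $\mathcal P(x)=x\epsilon_x^{-1}\in\mathbb KGe_\chi$ associated with $\chi$. Under this dictionary, $\sim$ requires equal factor sets, equal comparison functions, equal central scalars and congruent values on class sums. By [NS, Theorem 4.4], it is the relation $\ge_b$ between $\mathcal H$-triples of [Ch]. Without the condition on $z$, it is the relation $\ge_c$ of [NSV].

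Whether $xy$, with $y\in\mathbb KG$, centralizes $G$ depends on $x$ only through the automorphism it induces. Since both relations respect $\mathbf C_J(G)$, they depend only on the image of $U$ in $\mathrm{Aut}(G)\times\mathcal H$ (compare [NSV, Theorem 2.9]). When $A$ is not mentioned, it is any group inducing all automorphisms of $G$.

Let $A[B]$ be the group of elements of $A_B$ that act on $B$ as inner automorphisms. The following is essentially due to Dade [Da].

**Lemma 2.2.** (i) *Suppose that $\chi\in X$ and $\psi\in Y$ have the same stabilizer $U$. Then $z[\chi]\mapsto z[\psi]$ is a $U$-equivariant isomorphism between the parts of $\bar{\mathsf E}(\chi)$ and $\bar{\mathsf E}(\psi)$ over $A[B]/G$. If it extends equivariantly over a $U$-stable subgroup of 2-power index in $J/G$, then $\chi\approx_U\psi$.*

(ii) *We have $A[B]\le G\,\mathbf C_A(D)_e$. If $x\in\mathbf C_A(D)_e$ fixes an extension to $\mathbf N_G(D,e)$ of the canonical character of $e$, then $x\in A[B]$.*

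*Proof.* If $z$ is homogeneous, then a power of $z1_B$ lies in the local ring $\mathbf Z(B)$. So $z[\chi]$ and $z[\psi]$ are both non-zero if $z1_B$ is a unit, and both zero otherwise. Such units exist exactly in the degrees $A[B]/G$, and are unique up to $\mathbf Z(B)^\times$. This gives the isomorphism.

An equivariant extension of it is a $U$-stable section, over a normal subgroup, of the Baer difference of the two extensions. The quotient by this section is a central extension of a 2-group by $k^\times$. It splits uniquely, hence equivariantly. This proves (i).

If $z1_B$ is a unit, then $e\,\mathrm{Br}_D(z)\,e\ne0$, which gives the inclusion in (ii). Now let $x$ be as stated. It acts as an inner automorphism on $k\mathbf C_G(D)e$, a matrix algebra over $k\mathbf Z(D)$. So some unit $y\in k\mathbf C_G(D)ex$ centralizes $\mathbf C_G(D)$. The given character extends to $\mathbf N_G(D,e)\langle x\rangle$, and $y$ acts as a non-zero scalar on its reduction. Hence $\mathbf N_G(D,e)$ fixes $y$ modulo the radical. It follows that $\mathrm{Tr}_{D\mathbf C_G(D)}^N(y)$ is a unit of $k\mathbf C_A(D)_b1_b$. It is a relative trace from $D$, as $1_b$ is. So it equals $\mathrm{Br}_D(z)$ for some $z\in(\mathcal OGx)^G$, and $z1_B$ is a unit. ∎

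**Corollary 2.3.** *Suppose that $X\cong Y$ as $\mathcal T$-sets. Then $B$ is weakly good if $A_B/A[B]$ is a 2-group, or if $\varphi$ fixes every member of $Y$.*

*Proof.* The first case is Lemma 2.2(i). In the second case, the fixed points of $\varphi$ form a canonical complement to $k^\times$ in each $\bar{\mathsf E}(\xi)$. It contains every non-zero $z[\xi]$ with $z$ a class sum. Identify these complements. ∎

The next theorem is the first of our two main tools.

**Theorem 2.4.** *Let $Z\le\mathbf Z(G)$ be an $A$-stable 2-subgroup. If the block of $G/Z$ dominated by $B$ is weakly good for $A/Z$, then $B$ is good for $A$.*

*Proof.* *Step 1. It suffices to show that, for every $U$, each $\sim_U$-class meets $X^U$ and $Y^U$ in sets of equal size.*

Take a character in $X\sqcup Y$ whose stabilizer $U$ is maximal. Its class contains a character from the other set, necessarily with stabilizer $U$. Match the two orbits, remove them, and repeat. The equalities persist, because the relations are compatible with conjugation and with passing to subgroups.

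*Step 2. The classes can be described by extensions of characters.*

Fix $U$ and $\xi\in X^U\sqcup Y^U$. The elements of $\mathsf E(\xi)$ of order dividing $|J|$ generate a finite $U$-stable group $\mathsf E_0$ that maps onto $J/G$. Let $\hat J=J\times_{J/G}\mathsf E_0$. Then $G\trianglelefteq\hat J$, and $U$ acts on $\hat J$. Put $\hat H=\mathbf N_{\hat J}(D)$ and $\hat C=\mathbf C_{\hat J}(G)$.

Below, an *extension* of a member of $X$ means an extension to $\hat J$, and an extension of a member of $Y$ means an extension to $\hat H$. The map $(x,\epsilon)\mapsto x\epsilon^{-1}$ affords a $U$-invariant extension $\hat\xi$ of $\xi$. It lies over a linear character $\nu$ of $\hat C$, which is invariant under $\hat J$ and $U$.

For a linear character $\nu_1$ of $\hat C$, let $\mathcal C(\nu_1)$ be the set of $\eta\in X^U\sqcup Y^U$ having a $U$-invariant extension $\hat\eta$ over $\nu_1$ such that
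$$\hat\eta(z)/\eta(1)\equiv\hat\xi(z)/\xi(1)\pmod{J(\mathcal O)}\qquad\text{for all }z\in(\mathcal O\hat J)^G. \tag{1}$$
Here characters of $\hat H$ are extended by zero.

The representations $\rho$ affording extensions of $\eta$ correspond to the homomorphisms $\mathsf E_0\to\mathsf E(\eta)$ over $J/G$, by $\epsilon\mapsto\rho(x,\epsilon)^{-1}xe_\eta$. Therefore $\mathcal C(\nu)$ is the $\sim_U$-class of $\xi$. Likewise, $\mathcal C(\nu_{2'})$ consists of those $\eta\approx_U\xi$ for which $\mathsf E(\eta)/\mu_{\rm o}$ has a $U$-stable complement to $\mu_{\rm e}$ containing the images of all $ce_\eta$ with $c\in\mathbf C_J(G)$. In particular, $\mathcal C(\nu_{2'})$ depends only on the $\approx_U$-class of $\xi$.

*Step 3. Construction of a stable linear character.*

Consider the pairs $(Q,f)$, where $Q$ is a 2-subgroup of $\hat J$ and $f$ is a block of $\mathbf C_G(Q)$ with $\mathrm{Br}_Q(1_B)f\ne0$. By [KS, §3], the maximal pairs are $\hat J$-conjugate, and a maximal pair $(P,f_P)$ defines a saturated fusion system $\mathcal F$ on $P$. The group $PG/G$ is a Sylow 2-subgroup of $\hat J/G$, and we may assume that $P\cap G=D$.

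Then $(P,f_P)$ is also a maximal pair for $b$ and $N\trianglelefteq\hat H$. Its fusion system there is generated by maps between overgroups of $D$, so it is contained in $\mathcal F$.

Suppose that $\xi\in X$. (If $\xi\in Y$, replace $G,B,\hat J$ by $N,b,\hat H$ in this paragraph.) Write $1_B=\mathrm{Tr}_P^{\hat J}(a)$ with $a\in B^P$. As $\xi$ has height zero, $\xi(a)=\xi(1)/|\hat J:P|$ is a unit. Hence $m=\xi(i)$ is odd for some primitive idempotent $i\in B^P$. Since $\xi$ is even on proper relative traces, $i$ belongs to a local point $\gamma$ of $P$. After conjugation, $\mathrm{Br}_P(i)f_P\ne0$. Let $V$ afford $\hat\xi$, and define the linear character $\delta$ of $P$ by $\delta^m=\det(iV)$. It agrees with $\nu$ on $P\cap\hat C$.

Apply the characteristic idempotent of $\mathcal F$ [Ra] to $\delta$. We obtain an $\mathcal F$-stable linear character $\lambda$ of $P$. The idempotent has augmentation 1 and $\nu$ is $\hat J$-invariant, so the evaluation formula for the transfer shows that $\lambda$ still agrees with $\nu$ on $P\cap\hat C$.

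For a pair $(\langle u\rangle,f)$, define $\lambda(u,f)$ by conjugating the pair into $(P,f_P)$. Do the same for the pairs attached to $b$. The characteristic idempotent is unique, so $\lambda$ is fixed by the stabilizer of $(P,\gamma)$. All defect pointed groups are conjugate, so by the Frattini argument both functions $\lambda(u,f)$ are $U$-invariant.

*Step 4. There is a bijection $\mathcal C(\nu_{2'})\to\mathcal C(\nu)$ that respects $X$ and $Y$.*

For an extension $\hat\eta$, a 2-element $u$, and an element $s$ of odd order commuting with $u$, set
$$(\lambda*\hat\eta)(us)=\sum_f\lambda(u,f)\,\hat\eta(usf).$$
A Brauer pair of the block of $\hat\eta$ covers one of our pairs. That pair is unique up to conjugation by the centralizer, and covering is compatible with inclusion. Thus $\lambda$ defines a fusion-stable linear character of a defect group of that block, and the formula is the construction of [BrP]. So $\lambda*\hat\eta$ is an irreducible character. Its restriction $\lambda_D*\eta$ is irreducible of height zero, and lies in the block of $\eta$.

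The operation preserves $U$-invariance, and it multiplies the character of $\hat C$ by $\nu_2$. It does not change values on elements of odd order, so it preserves the block of the restriction to each intermediate group. A $G$-class sum in $Gx$ is central in $\langle G,x\rangle$, and similarly for $N$, so (1) is preserved. The inverse operation is given by $\lambda^{-1}$.

*Final step.* By Steps 2 and 4, all $\sim_U$-classes inside a given $\approx_U$-class have the same number $x$ of members in $X$, and the same number $y$ in $Y$. Let $r$ of these classes consist of characters trivial on $Z$. The class $\mathcal C(\nu_{2'})$ is one of them, so $r\ge1$. The relation $\approx$ for $G/Z$ implies $\approx$ for $G$, so the hypothesis gives $rx=ry$. Hence $x=y$. ∎

## 3. Morita Equivalences and Fields

Let $\mathcal O_0$ be the ring of integers of a large finite unramified extension of $\mathbb Q_2$, with residue field $k_0$. Suppose that a group $\Delta$ acts on a finite group $R$ and maps to $\mathcal H$. Let $M$ be a $\Delta$-stable absolutely indecomposable $\mathcal O_0R$-lattice or $k_0R$-module.

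Consider the pairs $(\delta,f)$, where $f$ is an additive bijection of $M$ compatible with the action of $\delta\in\Delta$ on $\mathcal O_0R$. Modulo $1+J(\mathrm{End}_R M)$, they form an extension $\Delta(M)$ of $\Delta$ by $k_0^\times$. If $R\trianglelefteq\Delta$, a *weak action* of $\Delta$ on $M$ is a splitting $\Delta\to\Delta(M)$ that extends the action of $R$.

Let $\Gamma=(A\times\mathcal H)_B$. Let $\Gamma'$ be a group mapping to $\mathcal H$ with finite kernel $A'$. Let $G'\le A'$ be normal in $\Gamma'$, and let $B'$ be a $\Gamma'$-stable block of $G'$. Suppose that $\Gamma/G\cong\Gamma'/G'$ over $\mathcal H$, and let $\Delta$ be the fibre product of $\Gamma$ and $\Gamma'$.

Finally, let $M$ be a Morita $(B,B')$-bimodule over $\mathcal O_0$ on which $\Delta$ acts weakly. Consider homogeneous units $z=xu^{-1}$ and $z'=x'u'^{-1}$ that centralize $G$ and $G'$, where $u\in B^\times$, $u'\in B'^\times$ and $(x,x')\in\Delta$. We say that they are *matched* if $(x,x')$ acts as $m\mapsto umu'^{-1}$.

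**Lemma 3.1.** *The bijection $\chi'\mapsto\chi$ induced by $M$ is equivariant and preserves heights. There are equivariant isomorphisms $\bar{\mathsf E}(\chi')\to\bar{\mathsf E}(\chi)$ that send $z'[\chi']$ to $z[\chi]$ whenever $z$ and $z'$ are matched. Every $z$ is matched with some $z'$, and conversely.*

*Proof.* The first assertion is clear. Let $V'$ afford $\chi'$. An element of $\mathsf E(\chi')$ over $x'$ amounts to an operator $t$ of finite order on $V'$ that induces $x'$. If $f$ represents the action of $(x,x')$, then $f\otimes t$ induces $x$ on $M\otimes_{B'}V'$. It has a power in $\mathcal O^\times$ and is well defined modulo $1+J(\mathcal O)$. So it determines an element of $\bar{\mathsf E}(\chi)$.

This map is an equivariant homomorphism, because the weak action is a homomorphism. If $z$ and $z'$ are matched, then $f\otimes u'$ is multiplication by $u$. Finally, given $z$, the map $u^{-1}f$ is left $B$-linear, so it is right multiplication by a unit $u'^{-1}$. The converse is symmetric. ∎

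**Theorem 3.2.** *Assume in addition that $M$ is the only homology of a splendid Rickard complex $C$ for $B$ and $B'$. Assume also that, for every 2-subgroup $R$ of $G\times G'$, the Brauer quotient $C(R)$ has homology in at most one degree. If $B'$ is weakly good, then $B$ is weakly good for $A$.*

*Proof.* *Step 1. The local bimodule.*

Regard $\bar C=k_0\otimes C$ and $\bar M=k_0\otimes M$ over $\mathbb F_2$, and let $M_R$ be the homology of $C(R)$. The complex $\mathrm{End}^\bullet_{\mathbb F_2}(\bar C)$ consists of 2-permutation modules, and all its Brauer quotients have homology only in degree 0. By a lemma of Bouc [BDR, Lemma A.3], it is homotopy equivalent to $\mathcal S=\mathrm{End}_{\mathbb F_2}(\bar M)$. Hence
$$\mathcal S(R)\cong\mathrm{End}_{\mathbb F_2}(M_R). \tag{2}$$
This algebra isomorphism is compatible with the action of $\mathbf N_{G\times G'}(R)$ and with the maps from $(k_0[G\times G'])^R$. In particular, the Brauer pairs of $C$ depend only on $M$, so $\Delta$ permutes them.

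We use the following facts on splendid equivalences [BP, §§10–11], [BM, §8]. The maximal Brauer pairs of $C$ are conjugate under $G\times G'$. One of them is $(R,e\otimes e')$, where $(D',e')$ is a maximal $B'$-pair and $R$ is the graph of an isomorphism $D'\to D$. Its stabilizer $I$ projects onto both $\mathbf N_G(D,e)$ and $\mathbf N_{G'}(D',e')$. Induction of $eC(R)e'$ from $I$ gives a Rickard complex for the Brauer correspondents $b$ and $b'$.

The terms of $eC(R)e'$ are projective $k_0[I/R]$-modules, and hence so is its only homology $V=eM_Re'$. Thus $V$ lifts to a 2-permutation lattice, and its automorphisms lift too. Inducing this lattice gives a Morita $(b,b')$-bimodule $M_1$.

*Step 2. The weak action passes to $M_1$.*

Let $\Delta_0$ be the stabilizer of $(R,e\otimes e')$, so that $\Delta=(G\times G')\Delta_0$. Let $(\delta,f)$ be a pair for $M$ with $\delta\in\Delta_0$. Then $f$ is $\mathbb F_2$-linear on $\bar M$ and normalizes $R$, so it acts on the algebra (2). Since $\mathbb F_2^\times=1$, this automorphism is induced by a *unique* $f_R\in\mathrm{GL}_{\mathbb F_2}(M_R)$.

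By uniqueness, $f\mapsto f_R$ is multiplicative, it gives the usual action of $I$, and $f_R=\mathrm{Br}_R(f)$ whenever $f$ commutes with $R$. In particular it is the identity on scalars. We obtain a morphism of extensions $\Delta_0(M)\to\Delta_0(V)$, and so a weak action of $\Delta_0$ on $V$. Lifting and inducing gives a weak action of $\mathbf N_\Delta(D\times D')$ on $M_1$.

*Final step.* Apply Lemma 3.1 to $M$, then the hypothesis on $B'$, then Lemma 3.1 to $M_1$. This gives an equivariant bijection $X\to Y$, together with equivariant isomorphisms of the groups $\bar{\mathsf E}$. It remains to show that if $M$ matches $z$ and $z'$, then $M_1$ matches lifts of $\mathrm{Br}_D(z)$ and $\mathrm{Br}_{D'}(z')$.

By Lemma 2.2(ii), we may take $x\in\mathbf C_A(D)_e$. Since $I$ projects onto $\mathbf N_G(D,e)$, we may choose $x'$ with $(x,x')\in\Delta_0$. Then $x'$ centralizes $D'$, so $u\in B^D$ and $u'\in B'^{D'}$. For $f(m)=umu'^{-1}$ we get
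$$f_R(v)=\mathrm{Br}_D(u)\,v\,\mathrm{Br}_{D'}(u')^{-1}\qquad(v\in V).$$
The two operators to be compared on $k_0\otimes M_1$ therefore differ by a bimodule automorphism that is trivial on $V$. Such an automorphism lies in $1+J(\mathrm{End})$, as required. ∎

## 4. The Reduction

Let $S$ be a non-abelian simple group with universal cover $\hat S$. For the iAMN condition it is enough to give, for each non-central defect group $D$ of $\hat S$, an $\mathrm{Aut}(\hat S)_D\times\mathcal H$-equivariant bijection between the height zero characters of the blocks with defect group $D$ and those of their Brauer correspondents. Corresponding characters $\chi,\psi$ must have the same central character, and must satisfy $\ge_b$ in the quotient by $\mathbf Z(\hat S)\cap\ker\chi$.

**Theorem 4.1** (Chen). *If every non-abelian simple section of $G$ satisfies the iAMN condition, then every block of $G$ is good.*

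This is displayed in [Ch, Theorem A] with the hypothesis imposed on all simple groups. The proof is an induction on $|G:\mathbf Z(G)|$. As noted in [Ch, §3.1], the induction may be confined to a class of groups closed under subgroups, quotients and central extensions. This gives the form above, which is the one we use.

We call $\hat S/\mathbf O_2(\hat S)$ the *odd cover* of $S$.

**Theorem 4.2.** *If all blocks of the odd cover of $S$ are weakly good, then $S$ satisfies the iAMN condition.*

*Proof.* Let $W\le\mathbf Z(\hat S)$ and $V=\hat S/W$. Then $V/\mathbf O_2(V)$ is a quotient of the odd cover by a central subgroup of odd order, so its blocks are weakly good. By Theorem 2.4, the blocks of $V$ are good. The resulting bijections preserve central characters, so they restrict to the characters that are faithful on $\mathbf Z(V)$. Choose them for representatives of the $\mathrm{Aut}(\hat S)_D\times\mathcal H$-orbits of pairs consisting of $W$ and a block, and extend equivariantly. ∎

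## 5. Dihedral Defect Groups

If $\mathbf N_G(D,e)=D\mathbf C_G(D)$ and $\theta$ is the canonical character, then $\lambda\mapsto(\lambda*\theta)^N$ is a $\mathcal T_e$-equivariant bijection
$$\mathrm{Irr}(D/D')\longrightarrow Y. \tag{3}$$
We count the Klein four-group as dihedral.

**Theorem 5.1.** *If $D$ is cyclic or dihedral, then $X\cong Y$ as $\mathcal T$-sets.*

*Proof.* Let $i$ be a source idempotent belonging to $(D,e)$. For $\chi\in X$ afforded by $V$, define $\delta(\chi)\in\mathrm{Irr}(D/D')$ by $\delta(\chi)^{\chi(i)}=\det(iV)$. The map $\delta$ is $\mathcal T_e$-equivariant, and $\delta(\lambda*\chi)=\lambda\delta(\chi)$ for fusion-stable $\lambda$. If $B$ is nilpotent, then $\delta$ is bijective and (3) finishes the proof.

Otherwise $D$ is dihedral, $|X|=4$ and $l(B)\in\{2,3\}$. We use the basic algebras and decomposition matrices in [Er].

Suppose that $l(B)=2$. Exactly one class of four-subgroups of $D$ is essential, so $\mathcal T_e$ acts trivially on $\mathrm{Irr}(D/D')$ and on $Y$. The decomposition matrix shows that both Brauer characters are fixed. It also shows that $X$ falls into two pairs $\{\chi,\lambda*\chi\}$ with different reductions. Since $\delta$ separates the members of each pair, $\mathcal T$ is trivial on $X$.

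Suppose that $l(B)=3$. The rows of the decomposition matrix indexed by $X$ are either $100,110,101,111$ or $100,010,001,111$. So, as a $\mathcal T$-set, $X$ is $\mathrm{IBr}(B)$ together with a fixed point.

If $|D|=4$, the same holds for $b$. By [CEKL], $B$ is source algebra equivalent to the principal block of $\mathsf A_4$ or $\mathsf A_5$. In both cases, taking the head of the Green correspondent is a bijection $\mathrm{IBr}(b)\to\mathrm{IBr}(B)$. It is clearly equivariant.

Now let $|D|\ge8$. The stable Auslander–Reiten quiver of $B$ has two tubes of rank 3. Taking vertices and Green correspondents matches them equivariantly with the two classes of four-subgroups of $D$; see [Er, V.4] and [Bl, §5]. There are three possible basic algebras.

- For $D(3\mathcal A)_1$, the only symmetry of the decomposition matrix exchanges two simple modules. These lie in different tubes.
- For $D(3\mathcal B)_1$, there is no symmetry, and exactly one of the tubes contains a simple module.
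- For $D(3\mathcal K)$, the only symmetry is a transposition. The tops and socles of the boundary modules of the two tubes define the two opposite cyclic orders on the simple modules.

In each case, an element of $\mathcal T_e$ acts on $X$ as a transposition if it exchanges the two classes of four-subgroups, and trivially otherwise. By (3), the same is true for $Y$. ∎

## 6. Theorem B for Quasi-simple Groups

By Theorem 4.2 and induction on $|S|$, Theorem B follows from the next result. Theorem A then follows from Theorem 4.1.

**Theorem 6.1.** *Let $G$ be the odd cover of a non-abelian simple group $S$. Assume that all smaller non-abelian simple groups satisfy the iAMN condition. Then every block $B$ of $G$ is weakly good.*

We keep these hypotheses. Thus Theorem 4.1 applies to every group whose simple sections are smaller than $S$. Blocks of defect zero need no argument. By [R2] and [NS], there is always an $H_B$-equivariant bijection $X\to Y$. In particular, $|X|=|Y|$ for every 2-block of every finite group.

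**Lemma 6.2.** *Let $P\in\mathrm{Syl}_2(G)$. There is an $\mathrm{Aut}(G)_P\times\mathcal H$-equivariant bijection $\mathrm{Irr}_{2'}(G)\to\mathrm{Irr}_{2'}(\mathbf N_G(P))$ satisfying $\ge_c$. If $\mathbf C_G(P)=\mathbf Z(P)\mathbf Z(G)$, it respects Brauer correspondence.*

*Proof.* Every simple group satisfies the inductive McKay–Navarro condition for $p=2$ [RS]. This gives such a bijection onto $\mathrm{Irr}_{2'}(M)$ for an invariant proper subgroup $M\ge\mathbf N_G(P)$. Apply Theorem 4.1 to $M$ and compose. Under the last hypothesis, blocks of maximal defect are determined by their central characters on $\mathbf Z(G)$, which the bijection preserves. ∎

**Theorem 6.3.** *Theorem 6.1 holds if $S$ is of Lie type in characteristic 2, other than $\mathrm{Sp}_4(2)'$, $G_2(2)'$ and ${}^2F_4(2)'$.*

*Proof.* By Humphreys' theorem, a block of positive defect has maximal defect. By [GLS, Corollary 3.1.4], the centralizer in $\mathrm{Aut}(S)$ of a Sylow 2-subgroup of $S$ is a 2-group. So Lemma 6.2 gives a bijection $X\to Y$. By Lemma 2.2(ii), $A[B]/G\mathbf C_A(G)$ is a 2-group. Over $A[B]$, the isomorphism given by $\ge_c$ differs from that of Lemma 2.2(i) by a homomorphism from this 2-group to $k^\times$. Hence they agree. ∎

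In the next two theorems $\mathrm{Out}(S)$ is a 2-group. By Corollary 2.3, we only need to show that $X\cong Y$ as $\mathcal T$-sets.

**Theorem 6.4.** *Theorem 6.1 holds if $S=\mathsf A_n$ with $n\ge8$.*

*Proof.* Let $B$ be covered by the block of $\mathsf S_n$ with core $\kappa$ and weight $w$, and put $c=|\kappa|$. By Theorem 5.1 we may assume that $w\ge3$. Let $P\in\mathrm{Syl}_2(\mathsf S_{2w})$. Then $D=P\cap\mathsf A_{2w}$ and $N=(\mathsf S_c\times P)\cap\mathsf A_n$. Fix $\tau\in P\setminus D$.

For a self-conjugate partition $\pi$ with diagonal hook lengths $h_i$, let $\varepsilon(\pi)$ be the Jacobi symbol $\bigl(\frac{2}{\prod h_i}\bigr)$. By [JK, Theorem 2.5.13], the two characters $\pi^\pm$ are fixed by $\mathcal I$, and $\varphi$ exchanges them exactly when $\varepsilon(\pi)=-1$. All other irreducible characters are rational.

One reaches the core of $\pi$ by repeatedly replacing a diagonal hook $h$ by $h-4$, or deleting the two hooks 3 and 1. Each move lowers the weight by 2 and changes the sign of $\varepsilon$. So $\varepsilon(\pi)=(-1)^{w/2}\varepsilon(\kappa)$ for the partitions in our block.

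The members of $Y$ are induced from the characters $\kappa^+\times\lambda$ of $\mathsf A_c\times D$, with $\lambda$ linear. Each $\lambda$ is rational, since $D$ is generated by involutions. Thus $\mathcal I$ is trivial on $Y$, while $\varphi$ acts as $\tau$ if $\varepsilon(\kappa)=-1$ and trivially otherwise.

Take a $\tau$-equivariant bijection $X\to Y$. If $4\mid w$, then $\mathcal H$ acts on $X$ by the same rule as on $Y$, and we are done. Otherwise $w$ is not a power of 2. Then $P$ is a direct product of two groups that both contain odd permutations, so $D'=P'$. Hence $\tau$ is trivial on $Y$, and so on $X$. In this case $\mathcal H$ is trivial on both sets. ∎

**Theorem 6.5.** *Theorem 6.1 holds if $S$ is sporadic, or is one of ${}^2F_4(2)'$, $\mathsf A_6$, $\mathsf A_7$, $\mathrm{PSU}_4(3)$, $\Omega_7(3)$, $G_2(3)$.*

*Proof.* The Sylow 2-subgroups of $S$ are self-centralizing [Ko], so Lemma 6.2 covers the blocks of maximal defect. By [La] and [At], the other blocks have cyclic or dihedral defect groups, with four exceptions. By Theorem 5.1, only these remain. We quote their characters from [At].

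The groups $HN$ and $M$ each have a block with $D$ semidihedral of order 16. Since $\mathrm{Aut}(D)$ is trivial on $D/D'$, the group $\mathcal T$ is trivial on $Y$. It is trivial on $X$ because the four degrees are distinct.

The group $Co_3$ has a block with $D=2^3$ and $N=\mathsf S_3\times(2^3{:}7{:}3)$; see [KMN]. Here $X$ consists of four rational characters and two pairs with field $\mathbb Q(\sqrt{-11})$. The set $Y$ consists of two rational characters, one pair with field $\mathbb Q(\sqrt{-7})$ and two pairs with field $\mathbb Q(\sqrt{-3})$.

The group $Ly$ has a block of defect 7. Here $N\le2.\mathsf A_{11}$, and $Y$ is the local set of the block of $\mathsf A_{11}$ with core $(2,1)$, described in the previous proof. The set $X$ consists of four rational characters, a pair of degree 48174 with field $\mathbb Q(\sqrt{-11})$, and a pair of degree 18395586 with field $\mathbb Q(\sqrt{21})$.

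In the last two cases $\mathrm{Out}(S)=1$. On both $X$ and $Y$, the group $\mathcal I$ is trivial and $\varphi$ is a product of two transpositions. ∎

From now on, $G=\mathbf G^F/Z$. Here $\mathbf G$ is simple and simply connected in odd characteristic, and $Z=\mathbf O_2(\mathbf G^F)$. The block $B$ lies in a series $\mathcal E_2(\mathbf G^F,s)$ with $s$ semisimple of odd order. Recall that $s$ is *isolated* if $\mathbf C^\circ_{\mathbf G^*}(s)$ lies in no proper Levi subgroup.

**Theorem 6.6.** *Theorem 6.1 holds for $B$ if $s$ is not isolated.*

*Proof.* Let $\mathbf L$ be dual to the smallest Levi subgroup containing $\mathbf C^\circ_{\mathbf G^*}(s)$. Let $L=\mathbf L^F$, and let $L^+$ be the stabilizer of $(\mathbf L,e_s^L)$ in $\mathbf G^F$. As $s$ has odd order, $L^+/L$ is cyclic of odd order. We use three results of [BDR], which hold over $\mathcal O_0$ (see [FK, §4]).

(a) The $e_s^L$-part of the complex of a Deligne–Lusztig variety for $\mathbf L$ extends to a splendid Rickard complex $C^+$ for $\mathbf G^F$ and $L^+$. Its only homology $M^+$ is a Morita bimodule (Theorem 7.7).

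(b) The restriction $M_0$ of $M^+$ to $\mathbf G^F\times L$ is independent of the parabolic subgroup (Theorem 7.2).

(c) For a 2-subgroup $R$ of $\mathbf G^F\times L$, the homology of $C^+(R)$ lies in a single degree, which depends only on the projection $Q$ of $R$ to $L$. This degree is the dimension of the corresponding variety for $\mathbf C_{\mathbf G}(Q)$ (proof of Theorem 7.6).

The group $Z$ acts freely on $C^+$, in the same way from both sides. Taking coinvariants gives a splendid Rickard complex for the quotients by $Z$. Each of its Brauer quotients is a direct sum of coinvariants of complexes $C^+(R)$, where all the $R$ have the same projection to $L$. So it too has homology in one degree. From now on we factor out $Z$ and keep the notation.

Let $c$ be a block of $L$ covered by the Morita correspondent of $B$. Modulo its graded radical, $(\mathcal O_0L^+_c1_c)^L$ is a twisted group algebra of the cyclic group $L^+_c[c]/L$, and so a product of copies of $k_0$. Apply the Fong–Reynolds theorem first to $L$ and then to $L^+_c[c]$. We obtain a group $L\le L_1\le L^+$ and a block $B_1$ of $L_1$ such that $M=1_BM^+1_{B_1}$ is a Morita $(B,B_1)$-bimodule and $B_1^L$ is local.

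Thus $M$ is absolutely indecomposable for $G\times L$, and $1_BM^+$ is induced from it. As $1_BM^+$ is indecomposable and $L^+/L$ is cyclic of odd order, $L_1$ is the full stabilizer in $L^+$ of the $G\times L$-module $M$.

Let $\Gamma_L$ be the stabilizer in $\Gamma=(A\times\mathcal H)_B$ of $\mathbf L$ and of the $G\times L$-module $M$. Automorphisms of $G$ permute the Deligne–Lusztig varieties, whose cohomology is defined over $\mathbb Z_2$. So (b) gives $\Gamma=G\Gamma_L$. Also, $\Gamma_L\cap G=L_1$.

Put $\Gamma'=\Gamma_L(M)$. The preimage of $L_1$ in $\Gamma'$ is $G'=L_1\times k_0^\times$. Letting $k_0^\times$ act by Teichmüller scalars, we view $M$ as a Morita bimodule for $B$ and a block $B'$ of $G'$.

Let $(\gamma,(\gamma',f))\in\Delta$ act on $M$ as $(\gamma\gamma'^{-1})f$, noting that $\gamma\gamma'^{-1}\in G$. The group $G'/L$ has odd order, and $1+J(\mathrm{End}_{G\times L}M)$ is a pro-2 group. By the Schur–Zassenhaus theorem, the representative $f$ can be chosen to be compatible with the action of $G'$. It is then unique modulo $1+J(\mathrm{End}_{G\times G'}M)$. So we have a weak action.

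The block $B'$ is good by Theorem 4.1, and Theorem 3.2 completes the proof. ∎

For isolated blocks we use the following lemma.

**Lemma 6.7.** *Let $B$ be a block of any finite group $G$, and let $(Q,f)$ be a $B$-Brauer pair such that $Q$ is a defect group of $f$. Put $W=\mathbf N_G(Q,f)/\mathbf C_G(Q)$. Let $D$ be a defect group of $f$ in $\mathbf N_G(Q,f)$, so that $W_2=D/Q\in\mathrm{Syl}_2(W)$. Suppose that $Q$ is characteristic in $D$ and that $\mathbf N_W(W_2)=W_2$.*

*Then $D$ is a defect group of $B$, and (3) applies. If moreover $W$ has 2-power index in the group induced by $\mathbf N_A(Q,f)$ on $Q$, then $A_B/A[B]$ is a 2-group.*

*Proof.* Let $(Q,f)\le(D,e)$. Then $\mathbf N_G(D,e)\le\mathbf N_G(Q,f)$, so $(D,e)$ is maximal. The group $\mathbf N_G(D,e)$ acts as a 2-group on $Q$, hence on $D/Q\le\mathrm{Aut}(Q)$, hence on $D$. Under the last hypothesis, the same holds for $\mathbf N_A(D,e)$, and Lemma 2.2(ii) applies. ∎

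By [Bo], an isolated element $s\ne1$ of odd order exists only in the following cases.

| $\mathbf G$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|
| $\mathbf C^\circ_{\mathbf G^*}(s)$ | $A_2$ | $A_2\tilde A_2$ | $A_2^3$ | $A_5A_2$ | $A_8,\ E_6A_2,\ A_4^2$ |

As in [R2], we call $B$ *maximal* if its defect groups in $\mathbf G^F$ have order $|\mathbf C_{\mathbf G^*}(s)^F|_2$. Let $F$ define an $\mathbb F_q$-structure, let $d$ be the order of $q$ modulo 4, and let $q'=\pm q\equiv1\pmod4$.

**Theorem 6.8.** *Theorem 6.1 holds for $B$ if $s\ne1$ is isolated and $B$ is maximal.*

*Proof.* We work in $\mathbf G^F$, which differs from $G$ only in type $E_7$. Put $\tilde G=\mathbf G^F$ unless $\mathbf G$ is of type $E_6$. In that type, take a regular embedding. Its group of rational points is the direct product of a central 2-group, which we discard, and a group $\tilde G$ containing $G$ with odd index. We lift $s$ to an element of odd order, and take $A\ge\tilde G$. In all cases the centralizer $\mathbf C$ of $s$ is now connected.

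Let $\Sigma$ be generated by $A\times\mathcal H$ and by multiplication with the linear characters of $\tilde G/\mathbf G^F$. The centralizer of a Sylow $\Phi_d$-torus of $\mathbf C$ is a maximal torus. Let $(\mathbf T,\theta)$ be dual to this torus and $s$, with root system $\Psi$ dual to that of $\mathbf C$. Put
$$T=\mathbf T\cap\tilde G,\qquad Q=\mathbf O_2(T),\qquad W=\mathbf N_{\tilde G}(\mathbf T,\theta)/T=W(\Psi)^F .$$
Let $W_2\in\mathrm{Syl}_2(W)$, and let $\Sigma_0$ be the stabilizer of $(\mathbf T,\theta,W_2)$. The stabilizer in $\Sigma$ of the series of $s$ is $\tilde G\Sigma_0$. As $W$ is a Weyl group, $\mathbf N_W(W_2)=W_2$.

On the weight lattice $\Lambda$, the map $F$ acts as $q'w$, where $w$ is a diagram automorphism of $\Psi$. The order $m$ of $w$ is at most 2, except that $m=4$ may occur for $A_4^2$, and $3\mid m$ may occur for $A_2^3$.

*Step 1. A Brauer pair.*

The group $Q$ contains the 4-torsion of the Sylow $\Phi_d$-torus of $\mathbf T\cap\mathbf G$. So $W$ is faithful on $Q$, by Minkowski's lemma. Hence $\theta$ is in general position for the connected centralizer $\mathbf M$ of $Q$. The character $\pm R_{\mathbf T}^{\mathbf M}(\theta)$ is irreducible of central defect, and it induces irreducibly to $\mathbf C_{\tilde G}(Q)$. It defines a block $f$ with defect group $Q$, and $\mathbf N_{\tilde G}(Q,f)/\mathbf C_{\tilde G}(Q)=W$. By [BDR, Theorem 4.14], $(Q,f)$ belongs to a block $\tilde B$ in the series of $s$.

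*Step 2. If $3\nmid m$, then $\mathbf M=\mathbf T$.*

Otherwise some root $\alpha$ is trivial on $Q$. So $\alpha=(q'w-1)x$ with $x\in\Lambda\otimes\mathbb Z_2$. Since $\alpha\notin2\Lambda$, we have $w\alpha\ne\alpha$.

Let $\pi=1+w+\dots+w^{m-1}$. Then $\pi\alpha=(q'-1)\pi x\in4\Lambda$. The vector $\pi\alpha/4$ has length at most $|\alpha|/2$ if $m=2$, and less than $|\alpha|$ if $m=4$, in which case $\Lambda=E_8$. So it is shorter than every non-zero vector of $\Lambda$, and $\pi\alpha=0$.

In $\mathbb Z_2[w]/(\pi)$, the element $q'w-1$ is a unit multiple of $w-1$. Hence $\alpha=(w-1)y$ with $y\in\Lambda\cap\ker\pi$. Then $|y|=|\alpha|/2$ if $m=2$, and $|y|\le|\alpha|/\sqrt2$ if $m=4$. This is again too short.

*Step 3. $\tilde B$ is the only maximal block in its series, and it has a $\Sigma$-equivariant bijection with its Brauer correspondent on height zero characters.*

By Jordan decomposition, the characters of largest possible defect in the series have labels $(t,\rho)$. Here $t$ is a 2-element centralizing a Sylow 2-subgroup of $\mathbf C^F$, and $\rho$ is a unipotent character of odd degree of its centralizer.

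That centralizer is connected. This needs comment only in type $E_7$, where $t$ has eigenspaces of dimensions 4 and 2, or is trivial, in the factor $\mathrm{PGL}_6$. Also, $\rho$ is determined by its multiplicities in the Deligne–Lusztig characters [GM, §4.5]. So $\Sigma_0$ permutes these characters as it permutes their labels.

Suppose first that $3\nmid m$. If $\mathbf G$ is simply laced, let $\mathbf K\ge\mathbf T$ be the subgroup with root system $\Psi$, and let $K=\mathbf K\cap\tilde G$. The same labels parametrize $\mathrm{Irr}_0(B_0(K))$, again equivariantly.

In types $G_2$ and $F_4$, define $\mathbf K$ using only the roots whose reflections generate $W_2$. The labels are unchanged, since for $\mathrm{PGL}_3^\pm(q)$ and for its Levi subgroup $\mathrm{GL}_2^\pm(q)$ they are the same: $t$ is a central 2-element of the latter, and $\rho$ is the trivial or the Steinberg character.

By Step 2 and the Fong–Reynolds theorem, we may take for the group $D$ of Lemma 6.7 a Sylow 2-subgroup of $\mathbf N_K(\mathbf T)$. The block $e$ is then determined by $(\mathbf T,\theta,D)$. Also $D\in\mathrm{Syl}_2(K)$. The coroots of $\Psi$ span a sublattice of odd index in the coroot lattice. So $D$ is a direct product of Sylow 2-subgroups of groups $\mathrm{SL}_n^\pm(q^j)$ with $n\ge3$ and $E_6^\pm(q)$. Each of these has a unique maximal abelian normal subgroup [R2, Introduction]. Thus $Q$ is characteristic in $D$.

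Lemma 6.7 now applies to both $\tilde B$ and $B_0(K)$. By Theorem 4.1 for $K$, the labels are in equivariant bijection with $\mathrm{Irr}(D/D')$.

Suppose next that $3\mid m$, so that $\mathbf C^F$ has type $A_2(\pm q^3)$. Then $W_2$ has order 2. For some $a\ge2$, either it exchanges the factors of $Q=C_{2^a}\times C_{2^a}$, or it acts on $Q=C_{2^{a+1}}$ by $x\mapsto x^{2^a-1}$. In both cases $H^1(W_2,Q)=H^2(W_2,Q)=0$. So $D=Q\rtimes W_2$, with a complement that is unique up to conjugacy, and $Q$ is characteristic. We obtain a canonical decomposition
$$\mathrm{Irr}(D/D')=\mathrm{Irr}(Q)^{W_2}\times\{\pm1\}. \tag{4}$$
The labels are the pairs $(t,\rho)$ with $t\in\mathrm{Irr}(Q)^{W_2}$ and $\rho$ trivial or Steinberg. So they again correspond equivariantly to $\mathrm{Irr}(D/D')$.

In both cases $|\mathrm{Irr}_0(\tilde B)|=|D:D'|$ by [R2]. So $\tilde B$ contains all the labelled characters, and Step 3 follows from (3).

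*Step 4. The theorem holds outside type $E_6$.*

The group $\mathbf N_A(Q,f)$ acts on $Q$ through scalars and automorphisms of $\Psi$ commuting with $F$. Since $\mathrm{Aut}(\Psi)/W(\Psi)$ is a 2-group, Lemma 6.7 and Corollary 2.3 apply.

In type $E_7$ we must pass to $\mathbf G^F/Z$. By Theorem 2.4, the bijection can be chosen to preserve central characters, so it descends. Inner automorphisms of $B$ induce inner automorphisms of the quotient block, so Corollary 2.3 applies there too.

*Final step. Type $E_6$.*

By Clifford theory, Step 3 gives an equivariant bijection between the $\tilde G_B$-orbits on $X$ and the corresponding orbits on $Y$.

Suppose that $F$ moves a component of $\Psi$. Then $\mathbf N_A(D,e)$ acts on $D$ as a 2-group. For $3\mid m$ this holds because $\mathrm{Aut}(D)$ is a 2-group, and otherwise it follows as in Step 4. So $A_B/A[B]$ is a 2-group, by Lemma 2.2(ii). In particular $\tilde G_B\le A[B]$. The orbits are therefore singletons, and Corollary 2.3 applies.

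Now suppose that $F$ fixes all three components. Then $B$ is $\tilde G$-stable. An element of $\mathbf N_G(\mathbf T,\theta_{T\cap G})$ permutes the components cyclically, so $\mathbf N_G(D,e)/D\mathbf C_G(D)$ has order 3. Moreover, $\mathbf N_G(D,e)\mathbf C_A(D)_e$ has 2-power index in $\mathbf N_A(D,e)$.

The group $\mathbf C_A(D)_e$ acts on the three extensions of the canonical character by translations, with kernel inside $A[B]$. On the other hand, $\tilde G\not\le A[B]$, because the semisimple character of $s$ restricts reducibly to $G$. Thus $\tilde GA[B]$ has 2-power index in $A_B$, and $\tilde G\cap A[B]=G\mathbf Z(\tilde G)$. Corresponding orbits have the same size, 1 or 3.

Consider two corresponding orbits of size 3. Let $\bar U$ be their stabilizer in $\mathrm{Out}(G)\times\mathcal H$. It contains the group $\langle\delta\rangle$ of diagonal automorphisms, with abelian quotient. Let $\iota$ be the product of an automorphism inverting $\mathbf T$ and an element of $\mathcal H$ inverting all roots of unity of order $3\cdot2^j$. It fixes $\theta_{T\cap G}$, every character of $Q$, and each component of $\Psi$. So $\iota\in\bar U$.

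Since $\iota$ inverts $\delta$, it has exactly one fixed point on each orbit, and $\mathbf C_{\bar U}(\iota)$ is a complement to $\langle\delta\rangle$. Matching the two fixed points therefore extends to a $\bar U$-equivariant bijection of the orbits. For these characters $A_\chi/A[B]$ is a 2-group, so Lemma 2.2(i) applies.

Finally, let $\chi$ and $\psi$ be corresponding $\tilde G$-fixed characters. Step 3 matches their extensions, compatibly with $\mathrm{Irr}(\tilde G/G)$ and with central characters. Identifying the corresponding splittings gives an equivariant isomorphism $\bar{\mathsf E}(\chi)\to\bar{\mathsf E}(\psi)$ over $\tilde G/G$. It agrees with the isomorphism of Lemma 2.2(i) over $G\mathbf Z(\tilde G)/G$. So the two combine over $\tilde GA[B]/G$, and that lemma applies again. ∎

**Theorem 6.9.** *Theorem 6.1 holds for the remaining non-principal blocks.*

*Proof.* For classical groups, the only unipotent 2-block is principal [CE, Theorem 21.14]. By [En] and [KM] (see also [R2]), the remaining blocks of positive defect come in three pairs. They lie in $E_7(q)$ with $s=1$, in $E_8(q)$ with $s=1$, and in $E_8(q)$ with $s$ of type $E_6A_2$. Each pair is attached to the two cuspidal unipotent characters $\rho_0=E_6^\pm[\zeta_3^{\pm1}]$, which have 2-defect zero.

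(a) In type $E_7$, the defect group in $G=S$ is dihedral, so $X\cong Y$ by Theorem 5.1. Two of the four members of $X$ are unipotent. Hence an element $x\in\mathbf N_A(D,e)$ of odd order is trivial on $X$, and so on $Y$. It follows that $x$ acts on $D$ as an element of $\mathbf N_G(D,e)$. The inertial quotient is cyclic, so the canonical character extends, and Lemma 2.2(ii) gives $x\in A[B]$. Now apply Corollary 2.3.

(b) In type $E_8$, take a subgroup of type $E_6A_2$. Let $\mathbf T_0$ be a maximal torus of the factor $A_2$ that contains a Sylow $\Phi_d$-torus of this factor. If $s\ne1$, choose the rational form dual to the centralizer of $s$. If $s=1$, choose the form for which $\mathbf T_0$ is a $\Phi_d$-torus.

Put $Q=\mathbf O_2(\mathbf T_0^F)$. Then $\mathbf C_G(Q)=\mathbf C_G(\mathbf T_0)$ is a Levi subgroup of type $E_6$. Each character $\hat s\rho_0$ lies in a block $f$ with defect group $Q$. The group $W$ of Lemma 6.7 is $W(A_2)^F$ if $s\ne1$, and $W(G_2)$ if $s=1$. In each case $Q$ is the only abelian subgroup of its order in $D$. Automorphisms act on $Q$ through scalars and $W(G_2)$.

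So all the conclusions of Lemma 6.7 hold, and the two pairs $(Q,f)$ belong to the two blocks in question. By Corollary 2.3, it remains to compare $X$ with $\mathrm{Irr}(D/D')$.

Let $s\ne1$. Then (4) holds, as before. By [R2, Proposition D], $X$ consists of the characters with labels $(t,\rho_0\otimes\rho)$. Here $\rho_0$ is fixed, $t\in\mathrm{Irr}(Q)^{W_2}$, and $\rho$ is trivial or Steinberg. So $X\cong Y$.

Let $s=1$. Then $W_2$ is generated by a long and a short reflection, and each of them exchanges the members of some basis of $Q$. So each lifts to an involution in $D$ that is unique up to conjugacy. Since $|Q:[Q,D]|=2$, the group $D/D'$ is elementary abelian and $\mathcal T$ is trivial on $Y$.

By [En] (see also [R2]), $X$ consists of four unipotent characters and four characters in the series of an involution with centralizer $E_7A_1$. In each series the four degrees are distinct. So $\mathcal T$ is trivial on $X$ as well, and $|X|=|Y|$. ∎

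**Theorem 6.10.** *Theorem 6.1 holds for the principal block.*

*Proof.* Lemma 6.2 gives an equivariant bijection for the union of the blocks of maximal defect. Theorems 6.6, 6.8 and 6.9 give one for the union of the non-principal ones. Cancelling, we obtain $X\cong Y$ as $\mathcal T$-sets.

If $N=D\mathbf C_G(D)$, then $Y=\mathrm{Irr}(D/D')$ is fixed pointwise by $\varphi$, and Corollary 2.3 applies. Otherwise, by [Ko], $S$ is ${}^2G_2(q)$, or $\mathrm{PSp}_{2n}(q)$ with $n\ge1$ and $q\equiv\pm3\pmod8$. The outer automorphisms of odd order are then field automorphisms. Each centralizes a subfield subgroup of odd index, and so lies in $A[B]$ by Lemma 2.2(ii). Corollary 2.3 applies again. ∎

This proves Theorem 6.1, and with it Theorems A and B. We close with the corollary.

*Proof of Corollary C.* By Theorem A, we may replace $B$ by $b$. Each $\psi\in Y$ lies over a linear character $\lambda$ of $D$, and $\mathbb Q(\zeta_n,\psi)=\mathbb Q(\zeta_n,\lambda)$ by [NRTV, §3]. Conversely, let $\lambda$ be linear and let $\theta$ be the canonical character. The characters of $N$ over $\lambda*\theta$ lie in $Y$, because $|\mathbf N_G(D,e):D\mathbf C_G(D)|$ is odd. Finally, the character table shows whether $D=1$, and for $D\ne1$ these fields determine $\exp(D/D')$. ∎

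## References

[At] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, *Atlas of Finite Groups*, Oxford, 1985.

[Bl] F. M. Bleher, Universal deformation rings and dihedral defect groups, *Trans. Amer. Math. Soc.* 361 (2009).

[BP] R. Boltje, P. Perepelitsky, $p$-permutation equivalences between blocks of group algebras, arXiv:2007.09253.

[Bo] C. Bonnafé, Quasi-isolated elements in reductive groups, *Comm. Algebra* 33 (2005).

[BDR] C. Bonnafé, J.-F. Dat, R. Rouquier, Derived categories and Deligne–Lusztig varieties II, *Ann. of Math.* 185 (2017).

[BM] J. V. Breland, S. K. Miller, Brauer pairs for splendid Rickard equivalences, arXiv:2312.10258.

[BrP] M. Broué, L. Puig, Characters and local structure in $G$-algebras, *J. Algebra* 63 (1980).

[BN] O. Brunat, R. Nath, The Navarro conjecture for the alternating groups, *Algebra Number Theory* 15 (2021).

[CE] M. Cabanes, M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge, 2004.

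[Ch] S. Chen, A reduction theorem for the Alperin–McKay–Navarro conjecture, arXiv:2609.33507.

[CEKL] D. Craven, C. Eaton, R. Kessar, M. Linckelmann, The structure of blocks with a Klein four defect group, *Math. Z.* 268 (2011).

[Da] E. C. Dade, Block extensions, *Illinois J. Math.* 17 (1973).

[En] M. Enguehard, Sur les $l$-blocs unipotents des groupes réductifs finis quand $l$ est mauvais, *J. Algebra* 230 (2000).

[Er] K. Erdmann, *Blocks of Tame Representation Type and Related Algebras*, Lecture Notes in Math. 1428, 1990.

[FK] N. Farrell, R. Kessar, Rationality of blocks of quasi-simple finite groups, *Represent. Theory* 23 (2019).

[GM] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge, 2020.

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, Amer. Math. Soc., 1998.

[Hu] X. Huang, Descent of equivalences for blocks with Klein four defect groups, *J. Algebra* 614 (2023).

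[JK] G. James, A. Kerber, *The Representation Theory of the Symmetric Group*, Addison-Wesley, 1981.

[KM] R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, *Ann. of Math.* 178 (2013).

[KS] R. Kessar, R. Stancu, A reduction theorem for fusion systems of blocks, *J. Algebra* 319 (2008).

[Ko] A. S. Kondrat'ev, Normalizers of the Sylow 2-subgroups in finite simple groups, *Math. Notes* 78 (2005).

[KMN] S. Koshitani, J. Müller, F. Noeske, Broué's abelian defect group conjecture holds for the sporadic simple Conway group $Co_3$, *J. Algebra* 348 (2011).

[La] P. Landrock, The non-principal 2-blocks of sporadic simple groups, *Comm. Algebra* 6 (1978).

[Ma] G. Malle, The Navarro–Tiep Galois conjecture for $p=2$, *Arch. Math.* 112 (2019).

[MM] A. Marcus, V.-A. Minuță, Character triples and equivalences over a group graded $G$-algebra, *J. Algebra* 565 (2021).

[N] G. Navarro, The McKay conjecture and Galois automorphisms, *Ann. of Math.* 160 (2004).

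[NRTV] G. Navarro, L. Ruhstorfer, P. H. Tiep, C. Vallejo, The field of values of the height zero characters, arXiv, April 2023.

[NS] G. Navarro, B. Späth, On Brauer's height zero conjecture, *J. Eur. Math. Soc.* 16 (2014).

[NSV] G. Navarro, B. Späth, C. Vallejo, A reduction theorem for the Galois–McKay conjecture, *Trans. Amer. Math. Soc.* 373 (2020).

[NT] G. Navarro, P. H. Tiep, Sylow subgroups, exponents, and character values, *Trans. Amer. Math. Soc.* 372 (2019).

[Ra] K. Ragnarsson, Classifying spectra of saturated fusion systems, *Algebr. Geom. Topol.* 6 (2006).

[Ro] G. R. Robinson, On the focal defect group of a block, characters of height zero, and lower defect group multiplicities, *J. Algebra* 320 (2008).

[R1] L. Ruhstorfer, Jordan decomposition for the Alperin–McKay conjecture, *Adv. Math.* 394 (2022).

[R2] L. Ruhstorfer, The Alperin–McKay and Brauer's height zero conjecture for the prime 2, *Ann. of Math.* 201 (2025); arXiv:2204.06373.

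[RS] L. Ruhstorfer, A. A. Schaeffer Fry, The McKay–Navarro conjecture for the prime 2, arXiv:2211.14237.

[Tu] A. Turull, The strengthened Alperin–McKay conjecture for $p$-solvable groups, *J. Algebra* 394 (2013).
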